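\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\cT{\mathcal{T}}
\def\cA{\mathcal{A}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cK{\mathcal{K}}
\def\rhot{\rho^{(2)}}
\def\sm{\smallsetminus}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Torsion and the transfinite term of the bipolar filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\{\cT_n\}$ be the bipolar filtration of the smooth concordance group of topologically slice knots. We show that $\Z^\infty\oplus\Z_2^\infty$ embeds in every quotient $\cT_n/\cT_{n+1}$, and also in the intersection $\bigcap_n\cT_n$. The first statement confirms a conjecture of Chen, and the second answers a question of Cha and Kim. The proof combines a $d$-invariant obstruction of Cha and Kim with Cheeger-Gromov invariants over a localized commutator series.
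\end{abstract}

\maketitle

\section{Introduction}

A knot may bound a locally flat disk in the 4-ball without bounding a smooth one. Topologically slice knots form a subgroup $\cT$ of the smooth concordance group, and this subgroup is large. It has infinite rank \cite{Endo}, and it contains infinitely many independent elements of order two \cite{HKL}.

To organize $\cT$, Cochran, Harvey and Horn \cite{CHH} defined the \emph{bipolar filtration}
\[
\cT\supset\cT_0\supset\cT_1\supset\cdots\supset\cT_\omega:=\bigcap_{n\ge0}\cT_n .
\]
Roughly, a knot lies in $\cT_n$ if it is slice in a positive definite and in a negative definite 4-manifold, whose homology is carried by surfaces lying in the $n$th derived subgroup of the disk complement. Cha and Kim \cite{CK} singled out two problems: to understand the quotients $\cT_n/\cT_{n+1}$, and to decide whether $\cT_\omega$ is nontrivial.

The quotient $\cT_n/\cT_{n+1}$ is known to have infinite rank. This is due to Cochran and Horn \cite{CH} for $n=0$, to Cha and Kim \cite{CK} for $n\ge2$, and to Kim, Kim and Kim \cite{KKK} for $n=1$. Refinements according to the Alexander polynomial are given in \cite{Cha21,KKK}. Torsion has been found only for $n=0$, by Chen \cite{Chen}, who conjectured that $\Z_2^\infty$ embeds in every quotient. To our knowledge, no nonzero element of $\cT_\omega$ has been found. The problem is also recorded as open in \cite[Section~2]{Cha21}.

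We prove the following.

\begin{theoremalpha}\label{thm:A}
For every $n\ge1$, the quotient $\cT_n/\cT_{n+1}$ has a subgroup isomorphic to $\Z^\infty\oplus\Z_2^\infty$.
\end{theoremalpha}

\begin{theoremalpha}\label{thm:B}
The transfinite term $\cT_\omega$ has a subgroup isomorphic to $\Z^\infty\oplus\Z_2^\infty$.
\end{theoremalpha}

With the case $n=0$ from \cite{CH,Chen}, Theorem~\ref{thm:A} proves Chen's conjecture. For $n=1$ the torsion is new even among knots which are not required to be topologically slice, since this case is excluded in \cite[Theorem~7.1]{CHH}.

For the knots of Theorem~\ref{thm:B}, the surfaces in both definite 4-manifolds have \emph{trivial} image in the fundamental group of the disk complement. So these knots would remain undetected if the derived series were replaced by any other series of subgroups. We do not show that our subgroups are summands. Also, the method does not apply to knots with Alexander polynomial one, such as the Whitehead double of the figure eight knot, which lies in $\cT_\omega$ by \cite{CHH}.

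\subsubsection*{Combining smooth and topological obstructions}

Our examples are modifications of a slice knot $Q\#-Q$, where $Q$ is the satellite of $9_{46}$ studied in \cite{CHH,CK}. Each of the two summands has a distinguished class in the Alexander module. Call them $\alpha_1$ and $\alpha_2$. By a theorem of \cite{CK}, $\alpha_1$ survives in a negative definite filling and $\alpha_2$ survives in a positive definite one. So both survive in a slice disk exterior.

For Theorem~\ref{thm:B}, we use a modification which is harmless as soon as \emph{either} curve dies, but creates a large $L^2$-signature when \emph{both} classes survive. The knot then has suitable definite fillings of each sign, and no slice disk.

For torsion, we make each modification together with its mirror image, and we must keep the two signatures from cancelling. The mirror symmetry acts on the span of $\alpha_1$ and $\alpha_2$ as a square root of~$2$, while the covering transformation acts as~$2$. A $p$-adic argument uses this to separate the two modifications, for all metabolizers at once.

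\subsubsection*{Comparison with earlier methods}

The strategy of excluding some metabolizers by $d$-invariants and the others by signatures is that of \cite{CHH,CK}, and our only Floer theoretic input is quoted from \cite{CK}. Three further ideas come from \cite{CHH}: using two different ribbon disks for positivity and negativity, doubling a positive knot with a negative clasp, and the sign constraint on $L^2$-signatures of definite fillings. Localizing to tell an infection from its mirror image is an idea of Cochran, Harvey and Leidy \cite{CHL11}. Lemma~\ref{lem:linking} is a variant of the Blanchfield duality arguments of \cite{COT,CHL09}.

\subsubsection*{Organization of the paper}

Section~\ref{sec:examples} constructs the knots and reduces both theorems to one independence statement. Section~\ref{sec:d} extracts what we need from the $d$-invariants. Section~\ref{sec:rho} completes the proof using Cheeger-Gromov invariants.

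\section{Examples and the first step of the proof}\label{sec:examples}

\subsection{Positons, negatons and infection}

We work in the smooth oriented category unless stated otherwise. Write $E(K)$ for the exterior of a knot $K$, $M(K)$ for its zero surgery, and $-K$ for its reversed mirror image. If $H_1(W)\cong\Z$ is generated by a meridian, put $\cA(W)=H_1(W;\Q[t^{\pm1}])$. The derived series of a group $G$ is denoted by $G^{(n)}$, and we set $G^{(\infty)}=\{1\}$.

\begin{definition}[{\cite[Definition~5.1]{CHH} for $n<\infty$}]
Let $0\le n\le\infty$. An \emph{$n$-negaton} for $K$ is a compact connected 4-manifold $V$ with $\partial V=M(K)$ such that:
\begin{enumerate}
\item $H_1(M(K))\to H_1(V)$ is an isomorphism, and $\pi_1(V)$ is the normal closure of a meridian;
\item $H_2(V)$ has a basis of disjointly embedded closed connected surfaces $F_l$ with $F_l\cdot F_l=-1$, whose fundamental groups map into $\pi_1(V)^{(n)}$.
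\end{enumerate}
An \emph{$n$-positon} is defined in the same way with $F_l\cdot F_l=+1$. A knot is \emph{$n$-negative}, \emph{$n$-positive} or \emph{$n$-bipolar} if it has an $n$-negaton, an $n$-positon, or both. For finite $n$, the subgroup $\cT_n\subset\cT$ consists of the classes of $n$-bipolar knots.
\end{definition}

A slice disk exterior is both an $\infty$-negaton and an $\infty$-positon. Taking the mirror image exchanges positivity and negativity. A knot which becomes slice after changing positive (respectively negative) crossings is $0$-positive (respectively $0$-negative) \cite[Proposition~3.1]{CHH}.

Let $\eta\subset E(K)$ be a curve which is unknotted in $S^3$. The \emph{infection} $K(\eta,J)$ is the satellite knot obtained by replacing a neighborhood of $\eta$ with $E(J)$. Here the meridian and longitude of $J$ are glued to the longitude and meridian of $\eta$, respectively. The first part of the next lemma is essentially \cite[Proposition~3.3]{CHH}.

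\begin{lemma}\label{lem:glue}
Let $V$ be an $n$-negaton for $K$.
\begin{enumerate}
\item If $\eta\in\pi_1(V)^{(r)}$, $J$ is $s$-negative and $r+s\ge n$, then $V$ is contained in an $n$-negaton for $K(\eta,J)$.
\item If $K'$ is concordant to $K$, then $V$ is contained in an $n$-negaton for $K'$.
\end{enumerate}
The same holds for positons.
\end{lemma}

\begin{proof}
For (1), take an $s$-negaton $W$ for $J$. Form $V'=V\cup W$ by identifying a neighborhood of $\eta$ with the surgery solid torus of $M(J)$. Then $\partial V'=M(K(\eta,J))$, $H_1(V')=H_1(V)$ and $H_2(V')=H_2(V)\oplus H_2(W)$. The group $\pi_1(W)$ is normally generated by $\eta$, so it maps into $\pi_1(V')^{(r)}$. Both conditions of the definition follow. For (2), attach to $V$ the homology cobordism obtained by zero surgery along the concordance.
\end{proof}

Let $T_N$ be the connected sum of $N$ right-handed trefoils, which is $0$-positive. Let $D$ be the untwisted positive Whitehead double of $T_1$. It is topologically slice \cite[Theorem~11.7B]{FQ}. It is also $\infty$-positive by Lemma~\ref{lem:glue}, being an infection of the unknot by $T_1$ along a null-homotopic curve.

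\subsection{A symmetric seed knot}\label{sub:seed}

Let $R=9_{46}$, with its standard Seifert surface made of a disk and two bands. Let $\alpha$ and $\beta$ be the linking circles of the bands, called $\alpha_J$ and $\alpha_D$ in \cite[Section~2.2]{CK}. They bound disjoint small disks in $S^3$. Cutting either band gives a two-component unlink. So it gives a ribbon disk, in whose exterior the corresponding linking circle is null-homotopic. In the Alexander module, $t\alpha=2\alpha$. Put
\[
Q=R(\beta,D).
\]
This knot is slice, by cutting the band linked by $\beta$.

Let $\phi$ be the involution $w\mapsto-w$ of $S^3=\mathbb{R}^3\cup\{\infty\}$. Tie $R$ into the vertical axis in a small ball about $(0,0,1)$, and tie in its $\phi$-image about $(0,0,-1)$. The result is $S=R\#-R$, and $\phi$ reverses the orientations of both $S^3$ and $S$. The horizontal unit circle is a meridian of $S$, which $\phi$ rotates by a half turn. Hence $\phi$ has a lift $\tilde\phi$ to the infinite cyclic cover of $E(S)$ which commutes with $t$ and satisfies $\tilde\phi^2=t$. Let $\alpha_1\in\cA(E(S))$ be the class of a lift of $\alpha$, and let $\alpha_2=\tilde\phi\alpha_1$. Then
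\begin{equation}\label{eq:action}
t\alpha_1=2\alpha_1,\qquad t\alpha_2=2\alpha_2,\qquad \tilde\phi\alpha_1=\alpha_2,\qquad \tilde\phi\alpha_2=2\alpha_1 .
\end{equation}

Let $\alpha'$ be a parallel copy of $\alpha$, bounding a parallel disk. Join $\alpha$ to $\phi(\alpha')$ by an arc in $E(S)$ which avoids the bands, the interiors of the small disks and its own $\phi$-image. Let $H$ be a thin regular neighborhood of the two circles and the arc. It is a genus two handlebody, and the circles give free generators $X,Y$ of $\pi_1(H)$. By winding the arc around $S$, arrange that in one lift of $H$ these generators represent $(\alpha_1,\alpha_2)$. In a lift of $\phi(H)$ their images then represent $(\alpha_2,2\alpha_1)$.

Adding neighborhoods of the disks bounded by $\alpha$ and $\phi(\alpha')$ to $H$ gives a 3-ball $B$. The balls $B$, $\phi(B)$ and the disks bounded by $\beta$, $\phi(\beta)$ are mutually disjoint. Since $B\sm H$ is a neighborhood of two arcs, general position allows any crossing change of a link in $H$, viewed as a link in $B$, to be performed inside $H$.

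\subsection{Construction of examples}\label{sub:construction}

For a group element $g$ and an integer $p\ge1$, put
\[
\theta(g)=2-g-g^{-1},\qquad \kappa_p=p(p+1),\qquad \delta_p(t)=1+\kappa_p\,\theta(t).
\]
Let $P_p$ be the boundary of a genus one surface made of a disk and two bands with unknotted cores, with Seifert matrix
\[
A_p=\begin{bmatrix}0&p+1\\ p&\pm1\end{bmatrix}.
\]
The second band has one full twist, whose sign is chosen so that its two crossings are negative. The Alexander polynomial of $P_p$ is $\delta_p$. Let $\xi$ be the linking circle of the first band. Write $P_p(J)=P_p(\xi,J)$, and write $P_p^k(J)$ for the $k$-fold iterate.

The knot $P_p$ is slice, since the core of its first band is a $0$-framed unknot. So $P_p(T_N)$ is $1$-positive by Lemma~\ref{lem:glue}. Changing one negative crossing of $P_p(T_N)$ makes the core of the second band a $0$-framed unknot, and so gives a slice knot. Thus $P_p(T_N)$ is $0$-bipolar. By Lemma~\ref{lem:glue} again,
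\begin{equation}\label{eq:iterate}
P_p^k(T_N)\text{ is $(k-1)$-bipolar for }k\ge1 .
\end{equation}

Using Dirichlet's theorem, choose odd primes $p_1<p_2<\cdots$ with $p_j\equiv1\pmod{p_i}$ for $i<j$. Then
\begin{equation}\label{eq:primes}
p_i\text{ divides }\kappa_{p_i}\text{ exactly once, and does not divide }\kappa_{p_j}\text{ for }j\ne i.
\end{equation}

From now on fix $n\in\{1,2,\ldots\}\cup\{\omega\}$. For each $i\ge1$ we define a 3-manifold $H_i$ with $\partial H_i=\partial H$, which will replace $H$. It depends on an integer $N_i$ to be chosen below.

\subsubsection*{The case of finite $n$}
Take curves $\eta_+,\eta_-\subset H$ in the homology classes $3X+2Y$ and $3X-2Y$. After crossing changes, they form an unlink in $B$. Let $H_i$ be obtained from $H$ by infecting along $\eta_+$ with $P_{p_{2i}}^n(T_{N_i})$ and along $\eta_-$ with $P_{p_{2i+1}}^n(T_{N_i})$.

\subsubsection*{The case $n=\omega$}
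Let $p=p_i$, and let $a$ be the boundary of a small disk in $H$. The group $\pi_1(H\sm a)$ is free on $X$, $Y$ and a meridian $m$ of $a$. Take a curve $b\subset H\sm a$ representing
\begin{equation}\label{eq:word}
w=m\cdot\bigl[X,[X^{-1},[Y,[Y^{-1},m]]]\bigr]^{\kappa_p},\qquad\text{where }[g,h]=ghg^{-1}h^{-1}.
\end{equation}
Note that $w$ becomes $m$ if either $X$ or $Y$ is set equal to~$1$. In particular $b$ is homotopic to $m$ in $B\sm a$. After changing crossings of $b$ with itself, we may therefore assume that $a\cup b$ is a Hopf link in $B$.

Perform zero surgery on $a\cup b$. This turns $B$ into a 3-ball again. In the surgered $H$, choose curves $u$ and $v$ which are homotopic to the meridians of $a$ and $b$ respectively, and which form an unlink in the new ball. Let $H_i$ be the result of infecting along both $u$ and $v$ with $P_1(T_{N_i})$.

\subsubsection*{The knots $K_i$}
In either case, replacing $H$ by $H_i$ turns $B$ into a 3-ball. Start with $S$. Infect along $\beta$ with $D$, and make the mirror image infection along $\phi(\beta)$, to obtain $Q\#-Q$. Then:
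\begin{itemize}
\item for odd $i$, replace $H$ by $H_i$;
\item for even $i$, replace $H$ by $H_i$, and replace $\phi(H)$ by a mirror copy of $H_i$ glued in via $\phi$.
\end{itemize}
Call the resulting knot $K_i$.

Each replaced piece lifts to the infinite cyclic cover, and is replaced by a piece with the same homology and the same inclusion-induced map from the homology of the boundary. By the Mayer-Vietoris sequence, $\cA(E(K_i))\cong\cA(E(S))$, compatibly with all curves outside these pieces. We keep the names $\alpha_1$ and $\alpha_2$.

Let $K_i^\flat$ be the knot constructed in the same way with the unknot in place of $T_{N_i}$. It does not depend on $N_i$. Let $c_i$ be its crossing number, and choose
\begin{equation}\label{eq:N}
N_i>2^ic_iC,\qquad\text{where }C=69\,713\,280 .
\end{equation}

\subsection{Bipolarity of the examples}

We first record the effect of the surgery used when $n=\omega$.

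\begin{lemma}\label{lem:handles}
Let $L\subset S^3$ be a knot disjoint from $H$, and let $L'$ be its image after the surgery on $a\cup b$. There is a concordance from $L$ to $L'$ whose exterior is obtained from $E(L)\times[0,1]$ by attaching a 1-handle and a 2-handle within $H\times1$. In the fundamental group of this exterior, $v$ is trivial, and $u$ becomes trivial if either $X$ or $Y$ is killed.
\end{lemma}

\begin{proof}
Regard $a$ as a dotted circle and $b$ as the attaching circle of a $0$-framed 2-handle. As $a\cup b$ is a Hopf link in $B$, these handles cancel when attached to $S^3\times[0,1]$. So the annulus $L\times[0,1]$ is the required concordance. The fundamental group of its exterior is obtained from $\pi_1(E(L))$ by adding the generator $m$ and the relation $w=1$. The curve $v$ is homotopic to the belt circle of the 2-handle, and $u$ is homotopic to $m$. The last assertion now follows from \eqref{eq:word}.
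\end{proof}

\begin{lemma}\label{lem:bipolar}
The knot $K_i$ lies in $\cT_n$, and it is $\infty$-bipolar if $n=\omega$. If $i$ is even, then $K_i=-K_i$.
\end{lemma}

\begin{proof}
For even $i$, the involution $\phi$ extends over the replaced pieces, so $K_i=-K_i$.

To see that $K_i$ is topologically slice, omit for a moment the infections along $\beta$ and $\phi(\beta)$. The resulting knot differs from $S$ only in that short segments of the bands linked by $\alpha$ and $\phi(\alpha)$ are retied inside $B\cup\phi(B)$. Cut these two bands and retract the loose ends out of the balls. We get the same link as we would from $S$, namely a three-component unlink. So this knot is ribbon. Infection by $D$ or its mirror image preserves the topological concordance class, so $K_i$ is topologically slice.

If $n$ is finite, $K_i$ is obtained from the slice knot $Q\#-Q$ by infections along null-homologous curves. The companions are $(n-1)$-bipolar by \eqref{eq:iterate}. So $K_i$ is $n$-bipolar by Lemma~\ref{lem:glue}.

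Let $n=\omega$. The knot $R\#-Q$ has a slice disk exterior in which $\alpha$ is null-homotopic. There the generator $X$ of $\pi_1(H)$ and the generator $\phi(Y)$ of $\pi_1(\phi(H))$ are both trivial. Attach the concordance of Lemma~\ref{lem:handles} for $H$, and for even $i$ also the one for $\phi(H)$. We obtain a slice disk exterior in which $u$ and $v$, and for even $i$ their mirror copies, are null-homotopic. To reach $K_i$ it remains to infect along these curves with $0$-bipolar knots, and along $\beta$ with the $\infty$-positive knot $D$. By Lemma~\ref{lem:glue}, $K_i$ is $\infty$-positive.

For negativity, start instead with a slice disk exterior of $Q\#-R$ in which $\phi(\alpha)$ is null-homotopic. Now $Y$ and $\phi(X)$ are trivial, and the companion along $\phi(\beta)$ is $\infty$-negative. The same argument applies.
\end{proof}

The rest of the paper proves the following statement.

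\begin{theorem}\label{thm:independence}
Let $K=\#_i\,a_iK_i$ be a finite linear combination, with some $a_i\ne0$ and with $|a_i|\le1$ for all even $i$. If $n$ is finite, then $K$ is not $(n+1)$-bipolar. If $n=\omega$, then $K$ is not slice.
\end{theorem}

By Lemma~\ref{lem:bipolar}, this says that the $K_i$ generate a copy of $\Z^\infty\oplus\Z_2^\infty$ in $\cT_n/\cT_{n+1}$ or in $\cT_\omega$, with the odd indices giving the free part. So it implies Theorems~\ref{thm:A} and~\ref{thm:B}.

\section{Use of Heegaard Floer $d$-invariants}\label{sec:d}

We use the following result.

\begin{theorem}[{Cha and Kim \cite[Section~5]{CK}}]\label{thm:CK}
If $V$ is a $1$-negaton for $Q$, then the class of $\alpha$ in $\cA(V)$ is nonzero.
\end{theorem}

In \cite{CK} the knot $Q$ is denoted by $K_0=R(U,D)$. The kernel of $\cA(M(Q))\to\cA(V)$ is a metabolizer, so it equals $\langle\alpha\rangle$ or $\langle\beta\rangle$. The first possibility is their Case~2, which they exclude using the $d$-invariants of infinitely many branched covers of $Q$.

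\begin{proposition}\label{prop:survive}
Let $V$ be a $1$-negaton for $K=\#_i\,a_iK_i$, and consider one of the summands $K_i$ with $a_i>0$. Then its class $\alpha_1$ is nonzero in $\cA(V)$. If $V$ is a slice disk exterior, its class $\alpha_2$ is nonzero in $\cA(V)$ as well.
\end{proposition}

\begin{proof}
Represent $\alpha_1$ by a parallel copy of $\alpha$ outside the replaced pieces. We enlarge $V$ to a $1$-negaton $V'$ for $Q$, in which this curve is homotopic to $\alpha\subset M(Q)$. Then Theorem~\ref{thm:CK} shows that $\alpha_1$ is nonzero in $\cA(V')$, and hence in $\cA(V)$.

First we undo the infections made inside the copies of $H$ and $\phi(H)$, in all summands. Each is an infection along a null-homologous curve $\eta$ with a $0$-bipolar knot $J$. Infect along a parallel of $\eta$ with the $0$-negative knot $-J$. By Lemma~\ref{lem:glue}(1), we get a larger $1$-negaton, for the knot in which the companion is $J\#-J$. A concordance from $J\#-J$ to the unknot induces a concordance which removes this infection and is a product away from $\eta$. Attach it using Lemma~\ref{lem:glue}(2).

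If $n=\omega$, next undo the Hopf link surgeries by attaching the concordances of Lemma~\ref{lem:handles}. We now have a $1$-negaton for a connected sum of copies of $Q$ and $-Q$. Finally, attach the concordance to $Q$ given by slice disks for all summands except the one containing our curve. Each concordance used is a product near that curve, so the result is the desired $V'$.

If $V$ is a slice disk exterior, then $-V$ is a $1$-negaton for $-K$. Reversing orientation turns the summand $-Q$ containing $\phi(\alpha)$ into $Q$. So the same argument applies to $\alpha_2$.
\end{proof}

\section{Use of Cheeger-Gromov invariants}\label{sec:rho}

Suppose that Theorem~\ref{thm:independence} fails for $K=\#_j\,a_jK_j$. Fix an index $i$ maximizing $2^ic_i|a_i|$. Replacing $K$ by $-K$ if necessary, assume $a_i>0$. Then
\begin{equation}\label{eq:max}
\sum_j c_j|a_j|\le 2^ic_ia_i\sum_{j\ge1}2^{-j}=2^ic_ia_i .
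\end{equation}
If $n$ is finite, put $k=n-1$ and let $V$ be an $(n+1)$-negaton for $K$. If $n=\omega$, put $k=1$ and let $V$ be a slice disk exterior for $K$. In both cases $V$ is a $(k+2)$-negaton. Write $\pi=\pi_1(V)$.

\subsection{Blocks and linking numbers}

For a regular cover with group $\Gamma$, write $\langle x,y\rangle=\sum_{g\in\Gamma}(x\cdot gy)g$ for the equivariant intersection number. It is linear in $x$ and conjugate linear in $y$.

Let $Z$ be a 3-manifold with some specified null-homologous curves, called \emph{axes}, and let $f\in\Q[H_1(Z)]$. We say that $(Z,f)$ has \emph{property \textup{(L)}} if the following hold in the universal abelian cover of $Z$, with rational coefficients.
\begin{itemize}
\item[(L1)] A power of $f$ annihilates the homology class of each lifted axis.
\item[(L2)] There are disjoint curves $u,v$, each parallel to an axis, and a 2-chain $c$ with $\partial c=f\tilde v$, such that $\langle c,\tilde u\rangle$ is invertible modulo $f$.
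\end{itemize}

\begin{lemma}\label{lem:L}
The following pairs, and their mirror images, have property \textup{(L)}.
\begin{enumerate}
\item $Z=E(P_p(J))$ and $f=\delta_p(t)$, for any knot $J$. The axis is the meridian of $J$.
\item $Z=H_j$ for $n=\omega$, and $f=1+\kappa_{p_j}\theta(X)\theta(Y)$. The axes are the meridians of the two companions $P_1(T_{N_j})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The knot $P_p(J)$ has Seifert matrix $A_p$, and the axis is the linking circle of the first band. The Alexander polynomial $\delta_p$ annihilates its class. Its Blanchfield self-pairing is, up to sign, the $(1,1)$-entry of $(t-1)(tA_p-A_p^T)^{-1}$, which is $\pm\theta(t)/\delta_p(t)$. So we may take $\langle c,\tilde u\rangle\equiv\pm\theta(t)$ modulo $\delta_p$. This is invertible, because $\delta_p-\kappa_p\theta=1$.

(2) The curves $a$ and $b$ are null-homotopic in $H$, so they lift to its universal abelian cover. The equivariant intersection number of $b$ with the disk bounded by $a$ is obtained by reading off the occurrences of $m$ in $w$. A commutator with $g$ multiplies this count by $g-1$, and $(g-1)(g^{-1}-1)=\theta(g)$. So by \eqref{eq:word} the count is $f$, which is invariant under the involution. For suitable lifts and orientations, the equivariant linking matrix of $a\cup b$ is therefore
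\[
\begin{bmatrix}0&f\\ f&r\end{bmatrix}
\]
for some $r$. After the surgery, the lifted meridians $\tilde u$ of $a$ and $\tilde v$ of $b$ satisfy $f\tilde v=0$ and $f\tilde u+r\tilde v=0$. Thus $f^2$ annihilates both.

Puncture a lift of the disk bounded by $a$ where it meets the lifts of $b$, and cap it off with the surgery disk of $a$. Suitably oriented, this gives a chain $c$ with $\partial c=f\tilde v$ and $\langle c,\tilde u\rangle=\pm1$. Homotopies of $u$ and $v$ change $\langle c,\tilde u\rangle$ only by multiples of $f$. Finally, the infections replace solid tori which lift to the cover by homology solid tori. This changes neither the homology of the cover nor the intersection numbers: meridian disks of the solid tori are replaced by Seifert surfaces.
\end{proof}

We define the \emph{blocks} of $M(K)$ as follows. For finite $n$, they are the exteriors of the companions $P_p^n(T_{N_j})$ and their mirror images. For $n=\omega$, they are the copies of the $H_j$ and their mirror images. Each block $Z$ has an associated prime $p$, and a polynomial and axes given by Lemma~\ref{lem:L}. Every axis is the meridian of a companion $P_{p'}^k(T_{N_j})$, for some $p'$, or of its mirror image. We call the innermost piece $E(\pm T_{N_j})$ of such a companion a \emph{leaf}.

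A block is \emph{positive} if its leaves are exteriors of sums of right-handed trefoils, and \emph{negative} otherwise. So in a summand $K_j$ the blocks coming from $H$ are positive and those coming from $\phi(H)$ are negative. In a summand $-K_j$ it is the other way around. The fundamental group of each block maps into $\pi^{(1)}$.

Recall that a group $\Gamma$ is \emph{PTFA} if it has a finite normal series with torsion-free abelian quotients. Then $\Q\Gamma$ is an Ore domain, with a skew field of fractions $\cK$ \cite[Proposition~2.5]{COT}. For a nontrivial homomorphism $\pi\to\Gamma$, we have
\begin{equation}\label{eq:rank}
\dim_\cK H_2(V;\cK)\le b_2(V)
\end{equation}
by \cite[Proposition~4.3]{COT}.

\begin{lemma}\label{lem:linking}
Let $\Gamma$ be a nontrivial PTFA quotient of $\pi/\pi^{(k+2)}$. Let $\cR$ be a subring of $\cK$ which contains $\Q\Gamma$ and is closed under the involution. Suppose that $Z\subset M(K)$, that $(Z,f)$ has property \textup{(L)}, and that $\pi_1(Z)\to\Gamma$ has abelian image. Then all axes of $Z$ vanish in $H_1(V;\cR)$ if and only if the image of $f$ is a unit of $\cR$.
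\end{lemma}

\begin{proof}
Over $Z$, the $\Gamma$-cover is induced from the universal abelian cover. So the chains and identities in (L1) and (L2) carry over to it. If $f$ is a unit, the axes vanish by (L1).

Conversely, suppose they vanish. Choose 2-chains $c_u,c_v$ in $V$, with coefficients in $\cR$, whose boundaries are $\tilde u$ and $\tilde v$. The surfaces $F_l$ of the negaton lift to the $\Gamma$-cover, and the lifts $\tilde F_l$ have intersection matrix $-I$. By \eqref{eq:rank}, they form a basis of $H_2(V;\cK)$. Adding $\sum_l\langle c_u,\tilde F_l\rangle\tilde F_l$ to $c_u$, we may assume that $c_u$ is orthogonal to every $\tilde F_l$. Then $c_u$ is orthogonal to every absolute 2-cycle, and in particular to $fc_v-c$. Pushing $c$ into a collar of the boundary, we obtain
\[
0=\langle fc_v-c,\,c_u\rangle=f\langle c_v,c_u\rangle\pm\langle c,\tilde u\rangle .
\]
So $\langle c,\tilde u\rangle\in f\cR$. By (L2) it follows that $1\in f\cR$, so $f$ is a unit.
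\end{proof}

\subsection{A localized commutator series}

Let $\cP^1=\pi^{(1)}$ and $\cP^2=\Ker\{\cP^1\to\cA(V)\}$. The group $G=\cP^1/\cP^2$ is a $t$-invariant subgroup of $\cA(V)$. A lift of a block $Z$ to the infinite cyclic cover determines a map $H_1(Z)\to G$. Let $f_Z\in\Q G$ be the image of the polynomial of $Z$. Changing the lift changes $f_Z$ by the action of a power of $t$. Each $f_Z$ has augmentation $1$ and is fixed by the involution.

Let $\Sigma\subset\Q G$ be the multiplicative set generated by all $t$-translates of the $f_Z$, where $Z$ ranges over the \emph{negative} blocks. Since $\pi/\cP^2=G\rtimes\Z$ and $\Sigma$ is $t$-invariant, we can form
\[
\cR_2=\Sigma^{-1}\Q[\pi/\cP^2].
\]
This is the skew Laurent polynomial ring over the commutative domain $\Sigma^{-1}\Q G$. It is a subring of the skew field of fractions of $\Q[\pi/\cP^2]$, closed under the involution.

Write $\Gamma_j=\pi/\cP^j$. For $j\ge2$ define inductively
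\[
\cP^{j+1}=\Ker\bigl\{\cP^j\to H_1(V;\Z\Gamma_j)\to H_1(V;\cR_j)\bigr\},\qquad\text{where }\cR_j=\Q\Gamma_j\text{ for }j\ge3 .
\]
Here the first map is the abelianization of $\cP^j$. Each $\cP^j$ is normal in $\pi$, and $\cP^j/\cP^{j+1}$ embeds in a rational vector space. So $\Gamma_j$ is PTFA and $\pi^{(j)}\subset\cP^j$.

\begin{lemma}\label{lem:leaves}
The meridian of every leaf lies in $\cP^{k+2}$. The meridians of the leaves of a block $Z$ all lie in $\cP^{k+3}$ if and only if $f_Z$ is a unit of $\cR_2$.
\end{lemma}

\begin{proof}
Consider an axis of $Z$. Up to mirror image, it is the meridian of some $P_{p'}^k(T_N)$. For $2\le j\le k+2$, let $Z_j$ be the exterior of $P_{p'}^{k+2-j}(T_N)$ inside this companion, and let $\mu_j$ be its meridian. Thus $\mu_2$ is the axis and $\mu_{k+2}$ is the meridian of a leaf.

The group $\pi_1(Z_j)$ is normally generated by $\mu_j$, and $\mu_{j+1}$ lies in its commutator subgroup. So
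\begin{equation}\label{eq:down}
\mu_j\in\cP^l\quad\text{implies}\quad\mu_{j+1}\in\cP^{l+1}.
\end{equation}
Since $\pi_1(Z)$ maps into $\cP^1$, we have $\mu_2\in\cP^2$. Hence $\mu_j\in\cP^j$ for all $j$.

Apply Lemma~\ref{lem:linking} to $Z$, $\Gamma_2$ and $\cR_2$. It says that all axes of $Z$ lie in $\cP^3$ if and only if $f_Z$ is a unit. In that case \eqref{eq:down} puts the meridians of all leaves in $\cP^{k+3}$.

Otherwise, choose an axis with $\mu_2\notin\cP^3$. Suppose inductively that $\mu_j\notin\cP^{j+1}$, where $j\le k+1$. Then $\pi_1(Z_j)$ has infinite cyclic image in $\Gamma_{j+1}$, generated by $\mu_j$. The element $\delta_{p'}(\mu_j)$ is not a unit of $\Q[\mu_j^{\pm1}]$. This subring is a direct summand of $\Q\Gamma_{j+1}$ as a module over itself, so $\delta_{p'}(\mu_j)$ is not a unit of $\Q\Gamma_{j+1}$ either. Since $j+1\le k+2$, Lemma~\ref{lem:linking} applies to $Z_j$ and $\Gamma_{j+1}$, and gives $\mu_{j+1}\notin\cP^{j+2}$. By induction, $\mu_{k+2}\notin\cP^{k+3}$.
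\end{proof}

\subsection{Separating a block from its mirror image}

By construction, $f_Z$ is a unit for every negative block. The next lemma shows that enough positive blocks escape this localization. It is the step which uses Section~\ref{sec:d}.

\begin{lemma}\label{lem:separate}
Each of the $a_i$ summands $K_i$ contains a positive block $Z$ such that $f_Z$ is not a unit of $\cR_2$.
\end{lemma}

\begin{proof}
Fix such a summand, with its classes $\alpha_1,\alpha_2\in\cA(V)$. By Proposition~\ref{prop:survive}, there is a $\Q$-linear map $\lambda\colon\cA(V)\to\Q$ with $\lambda(\alpha_1)\ne0$, and also with $\lambda(\alpha_2)\ne0$ if $n=\omega$. It need not be compatible with $t$. Put $x=\lambda(\alpha_1)$ and $y=\lambda(\alpha_2)$.

If $n$ is finite, choose a sign $\epsilon$ with $\epsilon xy\ge0$, and let $Z$ be the block attached along $\eta_\epsilon$. If $n=\omega$, let $Z=H_i$. Let $p$ be the prime of $Z$. For odd $i$, no negative block has the prime $p$. For even $i$ we have $a_i=1$, and the only negative block with the prime $p$ is the mirror copy $Z'$ of $Z$.

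Every polynomial $f_{Z''}$ of a block, and each of its $t$-translates, has the form $1+\kappa_q\prod_l\theta(g_l)$, where $q$ is the prime of the block and $g_l\in G$. Define the \emph{weight} of such an expression to be $\sum_l|\lambda(g_l)|$. By \eqref{eq:action}, the elements $g_l$ for $Z$ and $Z'$, written additively, and the weights $e$ of $f_Z$ and $e'$ of $f_{Z'}$ are as follows:
\[
\begin{array}{c|cc|cc}
 & Z & e & Z' & e'\\ \hline
n\text{ finite} & 3\alpha_1+2\epsilon\alpha_2 & 3|x|+2|y| & 3\alpha_2+4\epsilon\alpha_1 & 4|x|+3|y|\\
n=\omega & \alpha_1,\ \alpha_2 & |x|+|y| & \alpha_2,\ 2\alpha_1 & 2|x|+|y|
\end{array}
\]
In both cases $e<e'<2e$. The $t$-translates of $f_{Z'}$ have weights $2^re'$ with $r\in\Z$, by \eqref{eq:action}. So none of them has weight $e$.

Suppose that $f_Z$ is a unit of $\cR_2$. Comparing terms of degree zero in the skew Laurent polynomial ring, we see that it is a unit of $\Sigma^{-1}\Q G$. So $f_Zh=s$ for some $h\in\Q G$ and $s\in\Sigma$. Rescale $\lambda$ so that it is integral on the finitely many elements of $G$ involved, including all the $g_l$. This does not affect ratios of weights. The substitution $g\mapsto z^{\lambda(g)}$ then gives an equation in $\Q[z^{\pm1}]$. The image of $f_Z$ is symmetric and nonconstant, so it has a nonzero root $\zeta\in\overline\Q$. This is also a root of the image of one of the factors of $s$.

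Let $\nu$ be a valuation on $\overline\Q$ extending the $p$-adic valuation, with $\nu(p)=1$. We claim that for integers $e_l$,
\begin{equation}\label{eq:valuation}
1+\kappa_q\prod_l\theta(\zeta^{e_l})=0\quad\text{implies}\quad|\nu(\zeta)|\sum_l|e_l|=\nu(\kappa_q).
\end{equation}
Indeed, no $e_l$ is zero, since $\theta(1)=0$. If $\nu(\zeta)\ne0$, then $\nu(\theta(\zeta^{e_l}))=-|e_l|\,|\nu(\zeta)|$, and the claim follows. If $\nu(\zeta)=0$, then each $\theta(\zeta^{e_l})$ has nonnegative valuation, which forces $\nu(\kappa_q)=0$.

Apply \eqref{eq:valuation} to $f_Z$. By \eqref{eq:primes}, we get $|\nu(\zeta)|=1/e$. Now apply it to the factor of $s$ which vanishes at $\zeta$. Since $\nu(\zeta)\ne0$, \eqref{eq:primes} shows that this factor has the prime $p$, and then that it has weight $e$. We have seen that there is no such factor.
\end{proof}

\subsection{Estimating the Cheeger-Gromov invariant}

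Let $\psi\colon\pi_1(M(K))\to\Gamma=\Gamma_{k+3}$ be the natural map. We use three known facts about the Cheeger-Gromov invariant $\rhot(M(K),\psi)$.

\subsubsection*{Signature defect}
Since $\psi$ extends over $V$, the invariant equals $\sign^{(2)}_\Gamma(V)-\sign(V)$, and $|\sign^{(2)}_\Gamma(V)|\le\dim_\cK H_2(V;\cK)$ \cite[Section~5]{COT}. As $\sign(V)=-b_2(V)$, \eqref{eq:rank} gives
\begin{equation}\label{eq:lower}
\rhot(M(K),\psi)\ge0 .
\end{equation}

\subsubsection*{Additivity under infection}
Suppose that $K$ is obtained from a knot $K^\flat$ by infection with knots $J_l$ along an unlink of null-homologous curves, and that $\psi$ has abelian image on each $\pi_1(E(J_l))$. Then $\psi$ induces a homomorphism $\psi^\flat$ on $\pi_1(M(K^\flat))$, and
\begin{equation}\label{eq:additivity}
\rhot(M(K),\psi)=\rhot(M(K^\flat),\psi^\flat)+\sum_l\varepsilon_l\,\rho_0(J_l)
\end{equation}
by \cite[Lemma~2.3]{CHL09}. Here $\varepsilon_l$ is $0$ if $\psi$ kills the meridian of $J_l$, and is $1$ otherwise. The number $\rho_0(J)$ is the average over the circle of the Levine-Tristram signature function, so $\rho_0(T_N)=-\frac43N$.

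\subsubsection*{Universal bound}
If a knot $L$ has a diagram with $c$ crossings, then $|\rhot(M(L),\psi')|\le Cc$ for every homomorphism $\psi'$ of $\pi_1(M(L))$, where $C$ is the constant in \eqref{eq:N} \cite[Theorem~1.9]{Cha16}.

\begin{proof}[Proof of Theorem~\ref{thm:independence}]
The knot $K$ is obtained from $K^\flat=\#_j\,a_jK_j^\flat$ by infections which insert the leaves. By Lemma~\ref{lem:leaves}, the group of each leaf maps into the abelian subgroup $\cP^{k+2}/\cP^{k+3}$ of $\Gamma$. So \eqref{eq:additivity} applies.

The leaves of negative blocks contribute zero to the sum, by Lemma~\ref{lem:leaves} and the definition of $\Sigma$. The leaves of positive blocks contribute nonpositive amounts. By Lemmas~\ref{lem:leaves} and~\ref{lem:separate}, at least $a_i$ of them contribute $-\frac43N_i$ each. Finally, $K^\flat$ has a diagram with at most $\sum_jc_j|a_j|$ crossings. Using the universal bound, \eqref{eq:max} and \eqref{eq:N}, we obtain
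\[
\rhot(M(K),\psi)\le C\sum_jc_j|a_j|-\frac43N_ia_i\le a_i\Bigl(2^ic_iC-\frac43N_i\Bigr)<0 .
\]
This contradicts \eqref{eq:lower}. So Theorem~\ref{thm:independence} holds, and with it Theorems~\ref{thm:A} and~\ref{thm:B}.
\end{proof}

\begin{thebibliography}{CHL11}

\bibitem[Cha16]{Cha16} J.~C. Cha, \emph{A topological approach to Cheeger-Gromov universal bounds for von Neumann $\rho$-invariants}, Comm. Pure Appl. Math. \textbf{69} (2016), 1154--1209.

\bibitem[Cha21]{Cha21} J.~C. Cha, \emph{Primary decomposition in the smooth concordance group of topologically slice knots}, Forum Math. Sigma \textbf{9} (2021); arXiv:1910.14629.

\bibitem[CK21]{CK} J.~C. Cha and M.~H. Kim, \emph{The bipolar filtration of topologically slice knots}, Adv. Math. \textbf{388} (2021); arXiv:1710.07803.

\bibitem[Che19]{Chen} W. Chen, \emph{A note on $0$-bipolar knots of concordance order two}, Proc. Amer. Math. Soc. \textbf{147} (2019), 1773--1780.

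\bibitem[CHH13]{CHH} T.~D. Cochran, S. Harvey and P. Horn, \emph{Filtering smooth concordance classes of topologically slice knots}, Geom. Topol. \textbf{17} (2013), 2103--2162.

\bibitem[CHL09]{CHL09} T.~D. Cochran, S. Harvey and C. Leidy, \emph{Knot concordance and higher-order Blanchfield duality}, Geom. Topol. \textbf{13} (2009), 1419--1482.

\bibitem[CHL11]{CHL11} T.~D. Cochran, S. Harvey and C. Leidy, \emph{2-torsion in the $n$-solvable filtration of the knot concordance group}, Proc. Lond. Math. Soc. (3) \textbf{102} (2011), 257--290.

\bibitem[CH15]{CH} T.~D. Cochran and P.~D. Horn, \emph{Structure in the bipolar filtration of topologically slice knots}, Algebr. Geom. Topol. \textbf{15} (2015), 415--428.

\bibitem[COT03]{COT} T.~D. Cochran, K.~E. Orr and P. Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. (2) \textbf{157} (2003), 433--519.

\bibitem[End95]{Endo} H. Endo, \emph{Linear independence of topologically slice knots in the smooth cobordism group}, Topology Appl. \textbf{63} (1995), 257--262.

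\bibitem[FQ90]{FQ} M.~H. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[HKL16]{HKL} M. Hedden, S.-G. Kim and C. Livingston, \emph{Topologically slice knots of smooth concordance order two}, J. Differential Geom. \textbf{102} (2016), 353--393.

\bibitem[KKK19]{KKK} M.~H. Kim, S.-G. Kim and T. Kim, \emph{One-bipolar topologically slice knots and primary decomposition}, arXiv:1911.08055.

\end{thebibliography}

\end{document}
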